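\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\bS}{{\boldsymbol S}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathscr T}
\newcommand{\I}{\mathscr I}
\newcommand{\E}{\mathscr E}
\newcommand{\h}{\mathscr H}
\newcommand{\K}{\mathscr K}
\newcommand{\fK}{\mathfrak K}
\newcommand{\z}{\zeta}
\newcommand{\vk}{\varkappa}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Pf}{{\bf Proof. }}
\newcommand{\bl}{$\blacksquare$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Trace formulae for Lipschitz functions]{Trace formulae for arbitrary Lipschitz functions\\ of perturbed operators}
\author{Claude}
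\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ and $B$ be self-adjoint operators with trace class difference and spectral shift function $\xi$, and let $f$ be a Lipschitz function. The operator $f(B)-f(A)$ need not be of trace class. We prove that the series of its eigenvalues, taken in order of decreasing moduli, nevertheless converges to $\int f'\xi$. The same holds for unitary operators and, with analytic $f$, for contractions. In the same sense, the trace formula of any order $n$ holds as soon as $f^{(n)}$ is bounded. For self-adjoint operators these smoothness conditions are necessary. On the way we prove the endpoint weak type estimate for multiple operator integrals of divided differences of every order.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

The aim of this paper is to establish the trace formulae of perturbation theory without assuming any smoothness beyond the boundedness of the derivative that appears in them.

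Our starting point is the paper \cite{AP3} of Aleksandrov and Peller. They obtain Lipschitz type estimates in the Schatten--von Neumann classes $\bS_p$, $1\le p\le2$, for Besov functions of noncommuting contractions, and they ask what happens for functions that are merely Lipschitz. The case $p=1$ is the one on which trace formulae rest. In this case Lipschitz functions have remained out of reach even for a single operator, and this is the problem we take up.

If $A$ and $B$ are self-adjoint and $B-A\in\bS_1$, then there is a unique $\xi\in L^1(\R)$ such that the Lifshits--Krein formula
\begin{equation}\label{LK}
\trace\big(f(B)-f(A)\big)=\int_\R f'(t)\xi(t)\,dt
\end{equation}
holds for $f\in C_c^\infty(\R)$, see \cite{Kr1}. Krein asked whether \eqref{LK} is true for all Lipschitz functions. Farforovskaya \cite{F} showed that $f(B)-f(A)$ may fail to be in $\bS_1$. Peller \cite{Pe3} proved that \eqref{LK} holds for all pairs precisely when $f$ is operator Lipschitz. For unitary operators and contractions see \cite{Kr2}, \cite{AP1} and \cite{MNP}.

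For an arbitrary Lipschitz function, Nazarov and Peller \cite{NP} conjectured that the singular values of $f(B)-f(A)$ are $O(1/j)$. This was proved by Caspers, Potapov, Sukochev and Zanin \cite{CPSZ}. Such an estimate allows the partial sums of the eigenvalues to grow logarithmically.

We show that in fact they converge. Let $\lambda_j(Y)$ be the eigenvalues of $Y$ in order of nonincreasing moduli. Then {\it for every Lipschitz function} $f$,
\begin{equation}\label{main}
\sum_{j=1}^\infty\lambda_j\big(f(B)-f(A)\big)=\int_\R f'(t)\xi(t)\,dt.
\end{equation}
Thus Krein's question has a positive answer if the trace is understood as the sum of the eigenvalues. For real $f$, operator Lipschitzness decides only whether the convergence is always absolute. In particular, \eqref{LK} holds for each individual Lipschitz function and pair for which $f(B)-f(A)\in\bS_1$.

The same problem arises in higher orders. If $V\in\bS_n$, then there is $\eta_n\in L^1(\R)$ such that for smooth $f$ the Taylor remainder
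\begin{equation}\label{rem}
\mathcal R_n(f;A,V)=f(A+V)-\sum_{k=0}^{n-1}\frac1{k!}\frac{d^k}{dt^k}f(A+tV)\Big|_{t=0}
\end{equation}
has trace $\int f^{(n)}\eta_n$. This is due to Koplienko \cite{Ko} for $n=2$ and to Potapov, Skripka and Sukochev \cite{PSS1} for $n\ge3$. Peller \cite{Pe2} extended Koplienko's formula to a Besov class and asked whether the remainder is in $\bS_1$ whenever $f''$ is bounded and continuous. A counterexample was found in \cite{CLPST}. We prove that
\begin{equation}\label{mainn}
\sum_{j=1}^\infty\lambda_j\big(\mathcal R_n(f;A,V)\big)=\int_\R f^{(n)}(t)\eta_n(t)\,dt
\end{equation}
for every $n$ and every compactly supported $f$ with $f^{(n)}\in L^\infty$. For bounded operators the condition on the support is no restriction.

To get \eqref{mainn}, we prove that the multiple operator integral of the $n$th divided difference of $f$ maps
\begin{equation}\label{weak}
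\bS_{p_1}\times\dots\times\bS_{p_n}\to\bS_{1,\infty},\qquad \frac1{p_1}+\dots+\frac1{p_n}=1,\quad p_j<\infty,
\end{equation}
with norm at most $C\|f^{(n)}\|_{L^\infty}$. This is the endpoint of the main estimate of \cite{PSS1} and the higher order form of the Nazarov--Peller conjecture. Caspers, Sukochev and Zanin \cite{CSZ} proved \eqref{weak} for $|t|t^{n-1}$ and closely related functions and left the general case open; see also \cite{CR}. To the best of our knowledge, \eqref{main}, \eqref{mainn} and the general case of \eqref{weak} for $n\ge2$ are new.

In \S\,\ref{sums} we introduce a quasi-normed space $\cT$ that controls both the singular values and the sums of eigenvalues. Double operator integrals are estimated in \S\,\ref{doi} and multiple ones in \S\,\ref{moi}. We do not use the estimates of \cite{CPSZ} or \cite{PSS1}.

These results control sums of eigenvalues only when the two outer spectral measures of the integral coincide. This covers the derivative of $f(A+tV)$, but not the increment, and one cannot simply integrate, since $\cT$ is only quasi-normed. We get around this by making $t$ complex. The derivative then becomes harmonic in $t$, and in \S\,\ref{harm} we show that harmonic functions can be integrated in $\cT$.

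Formula \eqref{main} is proved in \S\,\ref{first} and formula \eqref{mainn} in \S\,\ref{higher}, together with their analogs for contractions. In \S\,\ref{HH} we give an application to functions of noncommuting operators, and in \S\,\ref{open} we list what remains open.

All Hilbert spaces are separable. The letter $C$ denotes constants that may depend on $n$ and on the exponents $p_j$, but not on the operators or the functions, unless the contrary is indicated. In \S\,\ref{sums} the constants are absolute.

\section{\bf Weak trace class and sums of eigenvalues}\label{sums}

Let $Y$ be a compact operator with singular values $s_1(Y)\ge s_2(Y)\ge\cdots$. Its eigenvalues $\lambda_j(Y)$ are counted with algebraic multiplicities, arranged in order of nonincreasing moduli, and completed by zeros if necessary. The order of eigenvalues of equal modulus will never matter. Put
$$
\tau_n(Y)=\sum_{j=1}^n\lambda_j(Y),\qquad \|Y\|_{1,\infty}=\sup_j js_j(Y).
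$$
The class $\bS_{1,\infty}$ is defined by the condition $\|Y\|_{1,\infty}<\infty$. We write $\|\cdot\|_p$ for the norm of $\bS_p$, and $Y_{[n]}$ for the sum of the first $n$ terms of the Schmidt expansion of $Y$.

The following lemma is essentially due to Kalton \cite{Ka2}. We prove it in the form we need.

\begin{lem}\label{kal}
Suppose that $s_j(Y)\le a/j$ for all $j$. If $\rank F\le2n$ and $\|Y-F\|\le a/n$, then
$$
|\tau_n(Y)-\trace F|\le Ca.
$$
If $s_j(Y)\le a/j$ only for large $j$, where $a>0$, then the same is true for $n\ge n_0(Y,a)$.
\end{lem}

\Pf Let $a=1$. Since $\sum_j\log(1+n^2/j^2)\le\pi n$, in both cases
$$
\sum_j\log\big(1+n^2s_j^2(Y)\big)\le4n.
$$
By Weyl's inequality, this remains true with $|\lambda_j|$ in place of $s_j$. Hence $|\lambda_n|\le e^2/n$, and at most $6n$ eigenvalues exceed $1/n$ in modulus.

Write $Y=F_0+Z$, where $F_0$ is the part of the Schmidt expansion with $s_j>1/n$. Then $\rank F_0\le6n$, $\|Z\|\le1/n$ and $\|Z\|_2^2\le6/n$. In particular, $|\trace(F-F_0)|\le16$. For $|z|=r=n/2$, the regularized determinant $\Delta(z)=\prod_j(1-z\lambda_j)e^{z\lambda_j}$ factors as
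$$
\Delta(z)={\det}_2(I-zZ)\,\det\big(I-z(I-zZ)^{-1}F_0\big)\,e^{z\trace F_0}.
$$
The first factor is at most $\exp(r^2\|Z\|_2^2/2)\le e^n$ in modulus. The second is at most $\prod_{s_j>1/n}(1+ns_j)\le e^{4n}$. So the function
$$
5n+\re(z\trace F_0)-\log|\Delta(z)|
$$
is nonnegative on the circle $|z|=r$. Its mean is at most $5n$ by Jensen's inequality, and hence so is the modulus of its first Fourier coefficient:
$$
\bigg|\frac r2\trace F_0-\sum_{r|\lambda_j|>1}\Big(\frac{r\lambda_j}2-\frac1{2r\bar\lambda_j}\Big)\bigg|\le5n.
$$
Thus $\trace F_0$ is within $C$ of $\sum_{r|\lambda_j|>1}\lambda_j$. This sum differs from $\tau_n(Y)$ by at most $6n$ terms, each of modulus at most $e^2/n$. \bl

Let $\cT$ be the set of compact operators for which
$$
\|Y\|_\cT=\|Y\|_{1,\infty}+\sup|\tau_n(Y)|<\infty,
$$
the supremum being taken over all $n$ and all admissible orderings. Note that $\|Y\|_\cT\le2\|Y\|_1$, and that $\|Y\|_\cT=\|Y\|_{1,\infty}$ if $Y$ is nilpotent.

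\begin{lem}\label{prop}
{\rm(a)} $\cT$ is a quasi-normed linear space, and $\|QY-YQ\|_\cT\le C\|Q\|\,\|Y\|_{1,\infty}$.

{\rm(b)} If $Y_m\to Y$ in the operator norm, then $\|Y\|_\cT\le C\liminf\|Y_m\|_\cT$.

{\rm(c)} There is $\vk\in(0,1]$ such that $\|\sum Y_m\|_\cT^\vk\le C\sum\|Y_m\|_\cT^\vk$ for every series that converges in the operator norm. The same holds for $\|\cdot\|_{1,\infty}$.

{\rm(d)} If $P_-$, $P$, $P_+$ are orthogonal projections with sum $I$ and $P_\pm YP_\pm=0$, then $\|PYP\|_\cT\le C\|Y\|_\cT$.

{\rm(e)} Let $\cT_0$ be the closure in $\cT$ of the finite rank operators. If $Y\in\cT_0$, then $js_j(Y)\to0$ and the series
$$
\Tr Y=\sum_{j=1}^\infty\lambda_j(Y)
$$
converges. The functional $\Tr$ is linear and continuous on $\cT_0$ and equals the trace on $\bS_1$.
\end{lem}

\Pf By Lemma \ref{kal}, $|\tau_n(Y)-\trace Y_{[n]}|\le C\|Y\|_{1,\infty}$. For (a), apply that lemma to $Y+Z$ with $F=Y_{[n]}+Z_{[n]}$, and to $QY-YQ$ with $F=QY_{[n]}-Y_{[n]}Q$. For (b), suppose that $\|Y_m\|_\cT\le a$. Then $s_j(Y)\le a/j$, and the lemma applies with the same $F=Y_{[n]}$ to $Y$ and to $Y_m$ for large $m$. Statement (c) follows from the Aoki--Rolewicz theorem and (b). In (d), the operator $Y-PYP$ is the sum of six off-diagonal blocks of $Y$, each of square zero.

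Finally, let $Y=Y'+Z$ with $Y'$ of finite rank. Then $s_j(Y)\le2\|Z\|_{1,\infty}/j$ for large $j$. The second part of Lemma \ref{kal} with $F=Y'+Z_{[n]}$ gives
$$
\limsup_{n\to\infty}|\tau_n(Y)-\trace Y'|\le C\|Z\|_\cT.
$$
This implies (e). \bl

We shall use (b) and (e) in the following way: {\it if $Y_m\in\cT_0$ is a Cauchy sequence in $\cT$ and $Y_m\to Y$ in the operator norm, then $Y\in\cT_0$ and $\Tr Y=\lim\Tr Y_m$.}

\section{\bf Double operator integrals}\label{doi}

In this section and in Subsection 4.1, $A$ is a self-adjoint operator on a finite-dimensional space, with spectral measure $E$ and eigenprojections $E_x$. For a function $\Phi$ of $n+1$ real variables put
$$
\I_\Phi(X_1,\dots,X_n)=\sum_{x_0,\dots,x_n}\Phi(x_0,\dots,x_n)E_{x_0}X_1E_{x_1}\cdots X_nE_{x_n}.
$$

Let $\fK$ be the algebra of functions $M$ on $\R^2$ that are locally Lipschitz off the diagonal and satisfy
$$
\|M\|_\fK=\sup|M|+\operatorname*{ess\,sup}_{x\ne y}|x-y|\,|\nabla M(x,y)|<\infty.
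$$
It contains the indicators of $\{x<y\}$, $\{x>y\}$ and $\{x=y\}$. It also contains the functions $(x-y)_\pm^{is}$, $s\in\R$, equal to $|x-y|^{is}$ if $\pm(x-y)>0$ and to $0$ otherwise. Their norms are at most $C(1+|s|)$.

\begin{thm}\label{lin}
If $M\in\fK$, then
$$
\|\I_MX\|_\cT\le C\|M\|_\fK\|X\|_1\qquad\text{and}\qquad\|\I_MX\|_p\le C_p\|M\|_\fK\|X\|_p,\quad1<p<\infty.
$$
\end{thm}

The second inequality is known, see \cite{CGPT}. To prove the first, we adapt Cuculescu's construction \cite{Cu} in the way Randrianantoanina \cite{Ra} used it for martingale transforms.

\begin{lem}\label{mart}
Let $\mathcal P_0,\dots,\mathcal P_N$ be partitions of $\sigma(A)$, each finer than the next. Let $M=\sum_{k=1}^NM_k$, where $M_k$ is constant on $J\times J'$ for all $J,J'\in\mathcal P_{k-1}$, and vanishes there unless $J\ne J'$ and both lie in the same element of $\mathcal P_k$. If each $\I_{M_k}$ is a contraction on $\bS_1$, then $\|\I_MX\|_{1,\infty}\le C\|X\|_1$.
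\end{lem}

\Pf We may assume that $X\ge0$ and $\trace X=1$. Put $\E_kY=\sum_{J\in\mathcal P_k}E(J)YE(J)$ and fix $\lambda>0$. Starting with $q_{-1}=I$, write
$$
q_{k-1}(\E_kX)q_{k-1}=G_k+B_k,\qquad0\le k\le N,
$$
where $G_k$ and $B_k$ are the parts of this operator that correspond to the eigenvalues in $[0,\lambda]$ and in $(\lambda,\infty)$. Let $q_k$ be $q_{k-1}$ minus the projection onto the range of $B_k$. Then $q_k$ is a projection, $\E_kq_k=q_k$, and $G_k=q_k(\E_kX)q_k$. Consequently,
$$
\E_{k-1}(G_k+B_k)=G_{k-1}\quad(k\ge1),\qquad\trace G_N+\sum_{k=0}^N\trace B_k=1.
$$
In particular, $q=q_N$ satisfies $\rank(I-q)\le1/\lambda$.

The map $\I_{M_k}$ commutes with left and right multiplication by $q_{k-1}$. Also, $\I_{M_k}\E_k=\I_{M_k}$ and $\I_{M_k}\E_{k-1}=0$. Therefore
$$
q(\I_MX)q=q(G+B)q,\qquad G=\sum_{k\ge1}\I_{M_k}G_k,\quad B=\sum_{k\ge1}\I_{M_k}B_k.
$$
Clearly, $\|B\|_1\le1$. The functions $M_k$ have disjoint supports and $|M_k|\le1$. Since $0\le G_{k-1}\le\lambda I$, we get
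\begin{align*}
\|G\|_2^2&\le\sum_{k\ge1}\big(\|G_k\|_2^2-\|\E_{k-1}G_k\|_2^2\big)
=\sum_{k\ge1}\big(\|G_k\|_2^2-\|G_{k-1}-\E_{k-1}B_k\|_2^2\big)\\
&\le\|G_N\|_2^2+2\lambda\sum_{k\ge1}\trace B_k\le2\lambda.
\end{align*}
The operator $\I_MX-q(G+B)q$ has rank at most $2/\lambda$. Hence at most $5/\lambda$ singular values of $\I_MX$ exceed $2\lambda$. \bl

{\bf Proof of Theorem \ref{lin}.} It suffices to prove that
\begin{equation}\label{w11}
\|\I_MX\|_{1,\infty}\le C\|X\|_1
\end{equation}
when $\|M\|_\fK\le1$ and $M$ vanishes on the diagonal. Indeed, the diagonal part of a function in $\fK$ gives a bounded map on $\bS_1$, while its parts above and below the diagonal produce nilpotent operators. This yields the estimate in $\cT$. The estimate in $\bS_p$ follows by interpolation with the obvious one in $\bS_2$ and by duality.

After an affine change of variable, $\sigma(A)\subset[\frac12,\frac12+\frac1{20}]$. Let $\mathcal D_0$ be the grid of half-open dyadic intervals of length at most $1$, and let $\mathcal D_1$ be its translate by $1/3$. Put
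$$
w_i(x,y)=\sup_{J\in\mathcal D_i}\frac{|x-y|}{|J|^2}\min\big\{\dist(x,\R\setminus J),\dist(y,\R\setminus J)\big\},\qquad i=0,1.
$$
For distinct $x,y\in\sigma(A)$ choose $\ell=2^{-\nu}$ with $10|x-y|\le\ell<20|x-y|$. The endpoints of the intervals of length $\ell$ in the two grids are at least $\ell/3$ apart. So the segment between $x$ and $y$ is at distance at least $\ell/10$ from all such endpoints of one of the grids, and $w_0+w_1\ge1/200$ at $(x,y)$. Thus on $\sigma(A)^2$ the function $M$ is the sum of the two functions
$$
L=\frac{Mw_i}{\max\{w_0+w_1,1/200\}},\qquad i=0,1.
$$

Fix $i$. The function under the supremum has Lipschitz constant at most $C/|J|$ and vanishes unless $x,y\in J$. In particular, $w_0,w_1\in\fK$. If $J'$ and $J''$ are the two halves of $J\in\mathcal D_i$, then $w_i\le|x-y|/|J|$ and $|\nabla w_i|\le C/|J|$ on $J'\times J''$. It follows that
\begin{equation}\label{dyad}
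|L|\le1\quad\text{and}\quad|\nabla L|\le C/|J|\quad\text{on }J'\times J''.
\end{equation}

For $j\ge1$ divide each $J'\times J''$ into squares of side $2^{-j}|J|$, and let $L^{(j)}$ be equal on each square to the value of $L$ at its center. Put $L^{(0)}=0$ and $L_j=L^{(j)}-L^{(j-1)}$. By \eqref{dyad}, $|L_j|\le C2^{-j}$ and $L=\sum_jL_j$ on $\sigma(A)^2$.

Let $L_{j,\nu}$ be the part of $L_j$ that corresponds to $|J|=2^{-\nu}$. It is given by a matrix indexed by the intervals of length $2^{-\nu-j}$. Each row has at most $2^j$ nonzero entries, and so its $\ell^2$ norm is at most $C2^{-j/2}$. This bounds the Schur multiplier norm, that is, the norm of $\I_{L_{j,\nu}}$ on $\bS_1$.

Now let $\nu$ run over one residue class modulo $j$, and take the partitions into intervals of the corresponding lengths $2^{-\nu}$. By Lemma \ref{mart}, the sum of these $\I_{L_{j,\nu}}$ maps $\bS_1$ to $\bS_{1,\infty}$ with norm at most $C2^{-j/2}$. There are $j$ classes, so by Lemma \ref{prop}(c),
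$$
\|\I_LX\|_{1,\infty}^\vk\le C\sum_{j\ge1}j\,2^{-\vk j/2}\|X\|_1^\vk.
$$
This proves \eqref{w11}. \bl

\section{\bf Weak type estimates for multiple operator integrals}\label{moi}

{\bf 4.1. Matrices.} Put $\bS_{(p)}=\bS_p$ for $p>1$ and $\bS_{(1)}=\cT$. We call a function $\Phi$ of $n+1$ variables {\it admissible} if $\I_\Phi$ is bounded as a linear map on the projective tensor product,
$$
\I_\Phi:\bS_{p_1}\widehat\otimes\cdots\widehat\otimes\bS_{p_n}\to\bS_{(p)},\qquad\frac1p=\sum_j\frac1{p_j}\le1,\quad p_j<\infty,
$$
for all such exponents, with bounds independent of $A$ and of the dimension. For $p=1$ this is more than a multilinear estimate. It allows us to average the arguments.

We denote divided differences by $f[x_0,\dots,x_n]$, and $x^{(m)}$ stands for $x$ repeated $m$ times.

\begin{thm}\label{adm}
Let $n\ge1$, let $m_0,\dots,m_n$ be positive integers with sum $N+1$, and let $f\in C^\infty(\R)$ satisfy $\|f^{(N)}\|_{L^\infty}\le1$. Then $f[x_0^{(m_0)},\dots,x_n^{(m_n)}]$ is admissible, with bounds depending only on $N$ and the exponents.
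\end{thm}

As in \cite{PSS1}, we eliminate the variables one at a time and separate variables by means of imaginary powers. The resulting integrals cannot be taken in $\cT$. We take some of them in the tensor product and replace the others with the maximum principle.

Put $u=x_0-x_1$ and $v=x_2-x_1$. A function of $u/v$ is understood to be zero when $v=0$, and similarly for $v/u$. Call $\Theta$ {\it separable} if it is a finite sum of functions of the form
$$
\int_\R M_s(x_0,x_1)M'_s(x_1,x_2)\,ds,\qquad\int_\R\|M_s\|_\fK\|M_s'\|_\fK\,ds<\infty.
$$
By Theorem \ref{lin}, the corresponding map $\int\I_{M_s}\otimes\I_{M'_s}\,ds$ is bounded on $\bS_{p_1}\widehat\otimes\bS_{p_2}$ for $1<p_1,p_2<\infty$.

\begin{lem}\label{bil}
Let $\chi\in C_c^\infty(\R)$, and let $\Theta$ be $\chi(u/v)$ or $\chi(v/u)$.

{\rm(i)} If $\chi(0)=0$, then $\Theta$ is separable.

{\rm(ii)} If $M\in\fK$, then $\Theta(x_0,x_1,x_2)M(x_0,x_2)$ is admissible, with bounds $C_\chi\|M\|_\fK$.
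\end{lem}

\Pf By symmetry, we may take $\Theta=\chi(r)$, where $r=u/v$. Define $\omega(r)=(1-r)^{-1}$ for $r<0$, $\omega(r)=1-r$ for $0\le r<1$, and $\omega(r)=0$ for $r\ge1$. Put $\psi=\chi-\chi(0)\omega^5$. Then $\psi(0)=0$, and the functions $t\mapsto\psi(\pm e^t)$ are in $C^4$ and decay exponentially together with four derivatives. By Fourier inversion,
$$
\psi(u/v)=\sum_{\alpha,\beta\in\{+,-\}}\int_\R g_{\alpha\beta}(s)\,u_\alpha^{is}\,v_\beta^{-is}\,ds,\qquad|g_{\alpha\beta}(s)|\le C_\chi(1+|s|)^{-4}.
$$
So $\psi(u/v)$ is separable, which proves (i). By H\"older's inequality and Theorem \ref{lin}, the product of a separable function and $M(x_0,x_2)$ is admissible. It remains to treat $\omega^5M$.

Since $1-r=(x_2-x_0)/(x_2-x_1)$, the set where $\omega\ne0$ consists of the regions
$$
\{x_0<x_1<x_2\},\qquad\{x_1\le x_0<x_2\}
$$
and of the two regions with the reversed inequalities. Fix one of them and a tensor $\mathbf X$ of norm $1$. Let $Y(z)=\I_{\Phi_z}\mathbf X$, where $\Phi_z=\omega^zM$ in this region and $\Phi_z=0$ elsewhere. As $0<\omega\le1$, the entire matrix function $Y$ is bounded for $\re z\ge0$.

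For real $s$, the function $\Phi_{is}$ is a product of three functions in $\fK$ that depend on $(x_0,x_1)$, $(x_1,x_2)$ and $(x_0,x_2)$ respectively. Theorem \ref{lin} gives
$$
\|Y(is)\|_{\bS_{(p)}}\le a|1+is|^2,\qquad a=C\|M\|_\fK.
$$
If $p>1$, we apply the maximum principle to $Z(z)=(1+z)^{-2}Y(z)$ and take $z=5$. If $p=1$, we apply it to the $k$th exterior power of $Z$ and obtain
$$
s_k(Z(5))^k\le\prod_{j\le k}s_j(Z(5))\le a^k/k!.
$$
Hence $\|Y(5)\|_{1,\infty}\le Ca$. The difference $x_2-x_0$ has a constant strict sign in our region, so $Y(5)$ is nilpotent and $\|Y(5)\|_\cT\le Ca$. \bl

{\bf Proof of Theorem \ref{adm}.} We use induction on $n$ with $N$ fixed. Divided differences of $f$ of order $N$ are bounded by $1$, and
$$
\frac\partial{\partial x}f[x^{(a)},y^{(b)}]=a\,\frac{f[x^{(a+1)},y^{(b-1)}]-f[x^{(a)},y^{(b)}]}{x-y}.
$$
So for $n=1$ our function belongs to $\fK$, and Theorem \ref{lin} applies.

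Let $n\ge2$ and denote our function by $\Phi$. Choose $\chi\in C_c^\infty(\R)$ with $\chi(r)+\chi(1/r)=1$ for $r\ne0$. Then
$$
1=\chi(u/v)+\chi(v/u)+{\bf1}_{\{u=v=0\}}.
$$
If $v\ne0$ and $r=u/v$, then for every list $\mathbf y$ of further nodes,
$$
f[x_1,x_2,\mathbf y]=r\,f[x_0,x_1,\mathbf y]+(1-r)f[x_0,x_2,\mathbf y].
$$
Apply this identity repeatedly until $x_1$ or $x_2$ disappears from each term. The coefficients are polynomials in $r$, and those of the terms without $x_2$ vanish at $r=0$. We use this expansion for $\chi(u/v)\Phi$, and the one with $x_0$ and $x_2$ interchanged for $\chi(v/u)\Phi$. On the set $\{u=v=0\}$, whose indicator is separable, we simply replace $x_1$ by $x_0$.

In this way $\Phi$ becomes a finite sum of products $\Theta\Psi$. Here $\Theta(x_0,x_1,x_2)$ is separable or is as in Lemma \ref{bil}, and $\Psi$ is a divided difference of order $N$ from which exactly one of $x_0,x_1,x_2$ is missing. By the inductive hypothesis, $\Psi$ is admissible. If $x_0$ or $x_2$ is missing, then $\Theta$ is separable by Lemma \ref{bil}(i).

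Suppose that $x_1$ is missing. If $n=2$, then $\Psi\in\fK$, and we have just seen that $\Theta\Psi$ is admissible. If $n\ge3$, then
$$
\I_{\Theta\Psi}(X_1,\dots,X_n)=\I_\Psi\big(\I_\Theta(X_1,X_2),X_3,\dots,X_n\big),
$$
and $\I_\Theta$ is bounded into $\bS_q$ because $1/q=1/p_1+1/p_2<1$.

In the remaining cases, $\I_{\Theta\Psi}$ is a bounded map of the tensor product into itself followed by one of the maps
$$
X_1\I_\Psi(X_2,\dots,X_n),\qquad\I_\Psi(X_1)X_2\quad(n=2),\qquad\I_\Psi(X_1,X_2X_3,\dots,X_n)\quad(n\ge3).
$$
By the inductive hypothesis and H\"older's inequality, the first two are bounded into $\bS_p$, and the third into $\bS_{(p)}$. \bl

{\bf 4.2. Self-adjoint operators, unitary operators and contractions.} We consider three settings, each with its own class of {\it test functions}:

(S) self-adjoint operators, possibly unbounded, and $f\in C_c^\infty(\R)$;

(U) unitary operators and trigonometric polynomials;

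(C) contractions and analytic polynomials.

\noindent
On the unit circle $\T$, derivatives and integrals are taken with respect to the complex variable.

In (U) and (C), the function $f[z_0,\dots,z_n]$ is a finite combination of monomials. The multiple operator integral $\I_f^{T_0,\dots,T_n}(X_1,\dots,X_n)$ is obtained by substituting $T_0^{k_0}X_1T_1^{k_1}\cdots X_nT_n^{k_n}$ for $z_0^{k_0}\cdots z_n^{k_n}$. In (C) this is the integral of
\begin{equation}\label{res}
(z-T_0)^{-1}X_1(z-T_1)^{-1}\cdots X_n(z-T_n)^{-1}
\end{equation}
against $f(z)\,dz/2\pi i$ over $|z|=2$. In (S) the multiple operator integral is the area integral of \eqref{res} against $-\pi^{-1}\bar\partial\tilde f$. Here $\tilde f$ is a compactly supported smooth extension of $f$ such that $\bar\partial\tilde f$ vanishes on $\R$ to infinite order.

We shall use the minimal unitary dilation $W$ of a contraction $T$ on $\h$, see \cite[Ch.~II]{SNF}. It acts on $\K_-\oplus\h\oplus\K_+$, where $W\K_+\subset\K_+$ and $W^*\K_-\subset\K_-$. If $P_-$, $P$, $P_+$ are the corresponding projections, then for every $Z$,
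\begin{equation}\label{corner}
P_\pm W^jPZPW^lP_\pm=0\qquad\text{if }j,l\ge0\text{ or }j,l\le0.
\end{equation}
If $T$ is completely nonunitary, then the spectral measure of $W$ is absolutely continuous.

\begin{thm}\label{wk}
Let $1/p_1+\dots+1/p_n=1$, $1\le p_j<\infty$. In each of the three settings, for every test function $f$,
$$
\big\|\I_f^{T_0,\dots,T_n}(X_1,\dots,X_n)\big\|_{1,\infty}\le C\|f^{(n)}\|_{L^\infty}\prod_{j=1}^n\|X_j\|_{p_j}.
$$
If $T_0=T_n$, then the same estimate holds in $\cT$. Moreover, for a unitary operator $W$,
\begin{equation}\label{loc}
\big\|\I_f^{W,W}(X)\big\|_\cT\le C\max_{z,w\in\sigma(W)}\big|f[z,w]\big|\cdot\|X\|_1.
\end{equation}
\end{thm}

\Pf Consider (S) and (U). Put $T=T_0\oplus\dots\oplus T_n$ and place $X_j$ in the entry $(j-1,j)$. If $T_0=T_n$, omit the last summand and place $X_n$ in the entry $(n-1,0)$, so that the result appears in the entry $(0,0)$. Thus it suffices to estimate $\I_f^{T,\dots,T}$ in $\cT$.

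By Lemma \ref{prop}(b), we may replace $T$ by a nearby operator with discrete spectrum contained in $\sigma(T)$, and then compress the $X_j$ to large finite-dimensional reducing subspaces. So we may assume that the space is finite-dimensional. In (S) the result is now Theorem \ref{adm}.

In (U), divide $\T$ into $n+2$ equal arcs and split the integral according to the arcs that contain $z_0,\dots,z_n$. Each term misses an arc. After a rotation we may therefore assume that $T=\gamma(A)$, where $\gamma(x)=(x-i)/(x+i)$ and $\|A\|\le C$. For $z_k=\gamma(x_k)$ and $g(x)=(x+i)^{n-1}f(\gamma(x))$, Lagrange's formula for divided differences gives
$$
f[z_0,\dots,z_n]=(2i)^{-n}g[x_0,\dots,x_n]\prod_{k=0}^n(x_k+i).
$$
In particular, $\|g^{(n)}\|_{L^\infty}\le2^n\|f^{(n)}\|_{L^\infty}$. We absorb the factors $A+iI$ into the $X_j$ and apply Theorem \ref{adm}. To get \eqref{loc}, interpolate $g|\sigma(A)$ piecewise linearly and apply Theorem \ref{lin} to the divided difference of the interpolant, keeping the values $g'(x)$, $x\in\sigma(A)$, on the diagonal.

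In (C), the integral is the compression to $\h$ of the integral for the minimal unitary dilations, with the $X_j$ extended by zero. If $T_0=T_n$, we use \eqref{corner} and Lemma \ref{prop}(d). \bl

\section{\bf An inequality for harmonic functions}\label{harm}

The following theorem replaces the integral form of the triangle inequality. Here $\vk$ is the exponent from Lemma \ref{prop}(c).

\begin{thm}\label{quad}
Let $\Omega$ be a bounded convex domain in $\mathbb C$ whose closure contains $0$ and $1$. There is a finite positive measure $\mu$ on $\Omega$ with the following property. If $\Phi$ is an $\bS_1$-valued function harmonic near $\overline\Omega$ and $D=\partial\Phi/\partial(\re\z)$, then
$$
\|\Phi(1)-\Phi(0)\|_\cT^\vk\le\int_\Omega\|D(\z)\|_\cT^\vk\,d\mu(\z).
$$
\end{thm}

We need a vector version of the Hardy--Littlewood subaveraging inequality. For estimates of this kind in quasi-Banach spaces see \cite{Ka1}.

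\begin{lem}\label{coef}
Let $D(re^{i\theta})=\sum_{m\in\mathbb Z}a_mr^{|m|}e^{im\theta}$ be an $\bS_1$-valued function harmonic near the closed unit disk, and let $\mathcal A$ be the mean of $\|D\|_\cT^\vk$ over the disk. Then
$$
\|a_m\|_\cT^\vk\le C(1+|m|)^2\mathcal A.
$$
\end{lem}

\Pf The number $\Lambda=\sup_m(1+|m|)^{-2}\|a_m\|_\cT^\vk$ is finite. Fix $m$, and put $b=1+|m|$ and $N=Kb$, where $K\ge2$ is an integer. Then
$$
a_mr^{|m|}e^{im\theta}=\frac1N\sum_{w^N=1}w^{-m}D(wre^{i\theta})-\sum_{j\ne0}a_{m+jN}\,r^{|m+jN|}e^{i(m+jN)\theta}.
$$
In the annulus $1-\frac1{2b}\le r\le1-\frac1{4b}$ we have $r^{|m|}\ge1/2$ and $r^{|m+jN|}\le e^{-|j|K/8}$. Applying Lemma \ref{prop}(c) and averaging over this annulus, we get
$$
\|a_m\|_\cT^\vk\le CKb^2\mathcal A+C\Lambda b^2\sum_{j\ne0}(jK)^2e^{-\vk|j|K/8},
$$
with $C$ independent of $K$. For a large absolute constant $K$ this gives $\Lambda\le CK\mathcal A+\Lambda/2$. \bl

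{\bf Proof of Theorem \ref{quad}.} Write $\Phi(\z)=\Phi_+(\z)+\Phi_-(\bar\z)$ with $\Phi_\pm$ analytic, and fix $\z_0\in\Omega$. By Taylor's formula at $\z_0$, the difference $\Phi(1)-\Phi(0)-D(\z_0)$ is a signed sum of the integrals
$$
\int_{[\z_0,\epsilon]}(\epsilon-\z)\Phi_+''(\z)\,d\z,\qquad\epsilon=0,1,
$$
and of the two similar integrals for $\Phi_-$. The term $D(\z_0)$ is estimated by Lemma \ref{coef} with $m=0$.

By convexity, $\dist(\z,\partial\Omega)\ge c|\z-\epsilon|$ on $[\z_0,\epsilon)$ for some $c>0$. So we can cut $[\z_0,\epsilon)$ into segments $I_k$ and find closed disks $\Delta_k\subset\Omega$ with the following properties: the radii $\rho_k$ decrease geometrically, $I_k$ lies in the concentric disk of radius $\rho_k/2$, and $|\z-\epsilon|\le C_\Omega\rho_k$ on $I_k$.

Let $a_m$ be the coefficients of $D$ in $\Delta_k$, rescaled to the unit disk. Since $\Phi_+''=\partial D/\partial\z$,
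$$
\int_{I_k}(\epsilon-\z)\Phi_+''(\z)\,d\z=\sum_{m\ge1}c_ma_m,\qquad|c_m|\le C_\Omega\,\rho_k\,m2^{-m}.
$$
By Lemmas \ref{coef} and \ref{prop}(c), the $\vk$th power of the quasi-norm of this operator is at most $C_\Omega\rho_k^\vk$ times the mean of $\|D\|_\cT^\vk$ over $\Delta_k$. For $\Phi_-$ we use the coefficients with $m\le-1$. It remains to apply Lemma \ref{prop}(c) once more and to note that $\sum_k\rho_k^\vk<\infty$. \bl

\section{\bf The Lifshits--Krein formula}\label{first}

We use the following known fact. In each of the settings (S), (U) and (C), if $T_1-T_0\in\bS_1$, then there is an integrable function $\xi$ on $\R$ or on $\T$, a {\it spectral shift function}, such that
$$
\trace\big(f(T_1)-f(T_0)\big)=\int f'\xi
$$
for all test functions. See \cite{Kr1}, \cite{Kr2} and \cite{MNP} respectively. In (S) the function $\xi$ is unique, vanishes outside the convex hull of the spectra, and satisfies $\|\xi\|_{L^1}\le\|T_1-T_0\|_1$.

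\begin{thm}\label{krein}
Let $T_1-T_0\in\bS_1$, and suppose that one of the following holds:

{\rm(S)} $T_0$ and $T_1$ are self-adjoint, and $f$ is a Lipschitz function on $\R$;

{\rm(U)} $T_0$ and $T_1$ are unitary, and $f$ is a Lipschitz function on $\T$;

{\rm(C)} $T_0$ and $T_1$ are contractions, and $f$ is analytic in the unit disk with $f'\in H^\infty$.

\noindent
Then $Y=f(T_1)-f(T_0)$ belongs to $\cT_0$,
\begin{equation}\label{est}
\|Y\|_\cT\le C\|f'\|_{L^\infty}\|T_1-T_0\|_1,
\end{equation}
and
$$
\sum_{j=1}^\infty\lambda_j(Y)=\int f'\xi.
$$
In particular, $s_j(Y)=o(1/j)$.
\end{thm}

We start with (U) and (C), and join $T_0$ to $T_1$ by an analytic family of contractions.

In (U), write $T_1=e^{iH}T_0$ with $H=H^*$ and $\|H\|_1\le\frac\pi2\|T_1-T_0\|_1$. We shall pass through the operator $e^{iH_+}T_0=e^{iH_-}T_1$, so let us assume for now that $H\ge0$. Put
\begin{equation}\label{pathU}
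T(\z)=e^{i\z H}T_0,\qquad\Omega=\{t+i\sigma:\ 0<t<1,\ 0<\sigma<1\}.
\end{equation}
In (C), put $V=T_1-T_0$, $s=\z(1-\z)$, and
\begin{equation}\label{pathC}
\begin{gathered}
T(\z)=(I+s|V^*|)^{-1}(T_0+\z V)(I+s|V|)^{-1},\\
\Omega=\{t+i\sigma:\ |\sigma|<\min(t,1-t)\}.
\end{gathered}
\end{equation}
Note that $2\re s\ge|\sigma|$ on the closure of this domain. In both cases $T(0)=T_0$, $T(1)=T_1$, the function $T(\z)-T_0$ is analytic near $\overline\Omega$ with values in $\bS_1$, and $\|T'(\z)\|_1\le C\|T_1-T_0\|_1$ in $\Omega$.

\begin{lem}\label{cnu}
Let $\z\in\Omega$. Then $T(\z)$ is a contraction. The subspace $\h_u$ of its unitary part reduces the whole family, and the family is constant on $\h_u$.
\end{lem}

\Pf In \eqref{pathU} the first statement is clear. If $x\in\h_u$, then $\|e^{-\sigma H}x\|=\|T(\z)^*x\|=\|x\|$, so $Hx=0$. This gives the second statement.

In \eqref{pathC}, put $x'=(I+s|V|)^{-1}x$ and $y'=(I+\bar s|V^*|)^{-1}y$. Since $T_0+tV$ is a contraction and $2\re s\ge|\sigma|$,
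\begin{align*}
|(T(\z)x,y)|&\le\|x'\|\,\|y'\|+|\sigma|\,(|V|x',x')^{1/2}(|V^*|y',y')^{1/2}\\
&\le\big(\|x\|^2-|s|^2\|Vx'\|^2\big)^{1/2}\big(\|y\|^2-|s|^2\|V^*y'\|^2\big)^{1/2}.
\end{align*}
So $T(\z)$ is a contraction. Taking $x\in\h_u$ and $y=T(\z)x$, we get $Vx'=V^*y'=0$, whence $x'=x$ and $y'=y$. Thus $V$ and $V^*$ vanish on $\h_u$. By \eqref{pathC}, $\h_u$ also reduces $T_0$, and the result follows. \bl

For a test function $g$ and a contraction $T$ put
$$
g(T)=\sum_{k\ge0}\widehat g(k)T^k+\sum_{k>0}\widehat g(-k)T^{*k}.
$$
Then $\Phi_g(\z)=g(T(\z))-g(T_0)$ is a harmonic function with values in $\bS_1$. Let $D_g=\partial\Phi_g/\partial(\re\z)$.

\begin{lem}\label{der}
Let $\z\in\Omega$. Then $\|D_g(\z)\|_\cT\le C\|g'\|_{L^\infty}\|T_1-T_0\|_1$. If $\|g'\|_{L^\infty}$ stays bounded and $\|g'\|_{L^1}\to0$, then $\|D_g(\z)\|_\cT\to0$.
\end{lem}

\Pf By Lemma \ref{cnu}, we may discard $\h_u$ and assume that $T=T(\z)$ is completely nonunitary. Let $W$ be its minimal unitary dilation, and extend operators on $\h$ by zero. Put $X=iHW$ in (U) and $X=T'(\z)$ in (C). We claim that
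$$
D_g(\z)=P\,\I_g^{W,W}(X)\big|\h.
$$
For $g(z)=z^k$, $k\ge0$, both sides are $\sum_{j+l=k-1}T^jT'(\z)T^l$. For $g(z)=z^{-k}$, which occurs only in (U),
$$
\I_g^{W,W}(X)=-i\sum_{j+l=k-1}W^{-j-1}HW^{-l},\qquad D_g(\z)=-i\sum_{j+l=k-1}T^{*(j+1)}HT^{*l}.
$$
This proves the claim. In all cases $P_\pm\I_g^{W,W}(X)P_\pm=0$ by \eqref{corner}. Hence, by Lemma \ref{prop}(d),
$$
\|D_g(\z)\|_\cT\le C\big\|\I_g^{W,W}(X)\big\|_\cT,
$$
and the first assertion follows from Theorem \ref{wk}.

Fix $\delta>0$. Let $F\subset\T$ be the closed set on which the uncentered Hardy--Littlewood maximal function of $g'$ is at most $\delta$. Then $|g[z,w]|\le\pi\delta/2$ on $F\times F$, and $|\T\setminus F|\le C\|g'\|_{L^1}/\delta$. Let $Q$ be the spectral projection of $W$ for $F$. Applying \eqref{loc} on the range of $Q$, we obtain
$$
\big\|\I_g^{W,W}(X)\big\|_\cT\le C\delta\|X\|_1+C\|g'\|_{L^\infty}\|X-QXQ\|_1.
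$$
The spectral measure of $W$ is absolutely continuous, so $Q\to I$ strongly as $\|g'\|_{L^1}\to0$. The last term therefore tends to $0$, and $\delta$ is arbitrary. \bl

{\bf Proof of Theorem \ref{krein}.} In (U) and (C), let $f_m$ be the Fej\'er means of $f$, and put $Y_m=f_m(T_1)-f_m(T_0)$. Then $Y_m\in\bS_1$ and $Y_m\to Y$ in the operator norm. Also, $\|f_m'\|_{L^\infty}\le\|f'\|_{L^\infty}$ and $f_m'\to f'$ almost everywhere. By Theorem \ref{quad},
$$
\|Y_m\|_\cT^\vk\le\int_\Omega\|D_{f_m}\|_\cT^\vk\,d\mu,\qquad
\|Y_m-Y_l\|_\cT^\vk\le\int_\Omega\|D_{f_m-f_l}\|_\cT^\vk\,d\mu.
$$
By Lemma \ref{der} and dominated convergence, the $Y_m$ satisfy \eqref{est} and form a Cauchy sequence in $\cT$. For a general pair of unitary operators, the same conclusion follows by adding the two steps that correspond to $H_+$ and $H_-$. Hence $Y\in\cT_0$, estimate \eqref{est} holds, and
$$
\Tr Y=\lim_m\trace Y_m=\lim_m\int f_m'\xi=\int f'\xi.
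$$

Now let $T_0$ and $T_1$ be bounded self-adjoint operators. By rescaling, we may assume that their norms are at most $1$. On $[-1,1]$ write $f=\varphi\circ\gamma$, where $\gamma(x)=(x-i)/(x+i)$ and $\varphi$ is Lipschitz on $\T$ with $\|\varphi'\|_{L^\infty}\le C\|f'\|_{L^\infty}$. Since $\|\gamma(T_1)-\gamma(T_0)\|_1\le2\|T_1-T_0\|_1$, case (U) gives \eqref{est}. It also shows that
\begin{equation}\label{conv}
\big\|f_m(T_1)-f_m(T_0)-Y\big\|_\cT\to0,\qquad f_m=\varphi_m\circ\gamma,
\end{equation}
where $\varphi_m$ are the Fej\'er means of $\varphi$. The functions $f_m$ are smooth, and $f_m'\to f'$ boundedly almost everywhere on $[-1,1]$. The trace formula follows as above.

Finally, let $T_0$ be an arbitrary self-adjoint operator, with spectral projections $E_k$ for $[-k,k]$. Put $V=T_1-T_0$, $V_k=E_kVE_k$ and $Z_k=f(T_0+V_k)-f(T_0)$. By the bounded case, $Z_k\in\cT_0$, the $Z_k$ satisfy \eqref{est}, and $\|Z_k-Z_l\|_\cT\le C\|f'\|_{L^\infty}\|V_k-V_l\|_1$. By the Birman--Solomyak inequality \cite{BS}, $\|Y-Z_k\|_2\le\|f'\|_{L^\infty}\|V-V_k\|_2$. The spectral shift function $\xi_k$ of the pair $T_0$, $T_0+V_k$ satisfies $\|\xi-\xi_k\|_{L^1}\le\|V-V_k\|_1$. Since $\|V-V_k\|_1\to0$, we can pass to the limit. \bl

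\section{\bf Trace formulae of higher order}\label{higher}

Let $n\ge2$ and $V=T_1-T_0\in\bS_n$. It is known that in the settings (S) and (C) there is an integrable function $\eta_n$ such that, for every test function, the remainder \eqref{rem} is of trace class and
$$
\trace\mathcal R_n(f;T_0,V)=\int f^{(n)}\eta_n.
$$
See \cite{Ko} and \cite{PSS1} for (S), and \cite{PS} and \cite{PSS2} for (C). For contractions the derivatives in \eqref{rem} are one-sided.

\begin{thm}\label{kop}
Let $n\ge2$ and $V=T_1-T_0\in\bS_n$. Suppose that one of the following holds:

{\rm(S)} $T_0$ and $T_1$ are self-adjoint, $f$ has compact support, and $f^{(n-1)}$ is Lipschitz;

{\rm(C)} $T_0$ and $T_1$ are contractions, and $f$ is analytic in the unit disk with $f^{(n)}\in H^\infty$.

\noindent
Then $Y=\mathcal R_n(f;T_0,V)$ belongs to $\cT_0$,
$$
\|Y\|_\cT\le C\|f^{(n)}\|_{L^\infty}\|V\|_n^n,\qquad\text{and}\qquad\sum_{j=1}^\infty\lambda_j(Y)=\int f^{(n)}\eta_n.
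$$
\end{thm}

\begin{lem}\label{dep}
Let $T_0$, $T_0+V$ and $T_0+V'$ be all self-adjoint or all contractions, where $V,V'\in\bS_n$ and $n\ge2$. Then for every test function $g$,
$$
\|\mathcal R_n(g;T_0,V)-\mathcal R_n(g;T_0,V')\|_\cT\le C\|g^{(n)}\|_{L^\infty}\|V-V'\|_n\big(\|V\|_n+\|V'\|_n\big)^{n-1}.
$$
\end{lem}

\Pf Put $K=V-V'$, $a=(z-T_0)^{-1}$, $b=(z-T_0-V)^{-1}$ and $c=(z-T_0-V')^{-1}$. The Taylor remainder of $b$ is $(aV)^nb=(aV)^{n-1}bVa$. So the operator to be estimated is obtained by integrating, as in \eqref{res}, the expression
$$
(aV)^{n-1}bVa-(aV')^{n-1}cV'a.
$$
By the resolvent identity, for $n=2$ this expression equals
$$
cKbKc+cV'aKc+aKcV'a,
$$
and for $n\ge3$ it equals
$$
(aV)^{n-1}bKa+(aV)^{n-2}(b-a)KcV'a+\sum_{j=0}^{n-2}(aV)^j\,aK\,(aV')^{n-2-j}cV'a.
$$
Every product here has the form \eqref{res}, contains $K$, and begins and ends with the same resolvent. It remains to apply Theorem \ref{wk} with $p_1=\dots=p_n=n$. \bl

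{\bf Proof of Theorem \ref{kop}.} Let $f_m$ be mollifications of $f$ in (S) and its Fej\'er means in (C). Then $\|f_m^{(n)}\|_{L^\infty}\le\|f^{(n)}\|_{L^\infty}$ and $f_m^{(n)}\to f^{(n)}$ almost everywhere. Put
$$
|g|_*=\int_\R|\widehat g(t)|(1+|t|)^{n-1}\,dt\quad\text{in (S)},\qquad|g|_*=\sum_{k\ge0}|\widehat g(k)|(1+k)^{n-1}\quad\text{in (C)}.
$$
Since $f^{(n)}\in L^2$, the Cauchy--Schwarz inequality gives $|f|_*<\infty$ and $|f-f_m|_*\to0$. Termwise differentiation of $e^{it(T_0+sV)}$ or $(T_0+sV)^k$ with respect to $s$ shows that the remainder is defined whenever $|g|_*<\infty$, and that $\|\mathcal R_n(g;T_0,V)\|\le C_V|g|_*$. As $n\ge2$, the same bound holds in the trace norm if the perturbation is of trace class.

Next, $V$ can be approximated in $\bS_n$ by finite rank operators $V'$ for which $T_0+V'$ is of the same kind as $T_0$. This is obvious in (S). In (C), put $S=T_0+V_{[k]}$ and take its polar decomposition $S=U|S|$. Since $T_0$ and $T_1$ are contractions, the minimax principle shows that $(|S|-I)_+$ has finite rank and that its singular values do not exceed those of $V-V_{[k]}$. So we can take $T_0+V'=S-U(|S|-I)_+$.

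Put $Y_m=\mathcal R_n(f_m;T_0,V)$. Then $Y_m\in\bS_1$ and $Y_m\to Y$ in the operator norm. For fixed $V'$, we have $\|\mathcal R_n(f_m-f_l;T_0,V')\|_1\to0$. Hence, by Lemma \ref{dep},
$$
\limsup_{m,l\to\infty}\|Y_m-Y_l\|_\cT\le C\|f^{(n)}\|_{L^\infty}\|V-V'\|_n\big(\|V\|_n+\|V'\|_n\big)^{n-1}.
$$
Thus $Y_m$ is a Cauchy sequence in $\cT$. It follows that $Y\in\cT_0$ and $\Tr Y=\lim\int f_m^{(n)}\eta_n=\int f^{(n)}\eta_n$. The estimate for $\|Y\|_\cT$ follows from Lemma \ref{dep} with $V'=0$ and Lemma \ref{prop}(b). \bl

{\bf Remark.} In (S) the smoothness assumptions of Theorems \ref{krein} and \ref{kop} cannot be weakened. Let $n\ge1$, let $f\in C^{n-1}(\R)$ be real, and let $r(a,v)$ be its scalar Taylor remainder. If $|r(a,v)|\le C|v|^n$ for all $a$ and all small $v$, then the $n$th differences of $f$ are uniformly $O(|v|^n)$, and so $f^{(n)}\in L^\infty$. Otherwise there are $a_k$ and $v_k$ such that $0<|v_k|^n\le2^{-k}$, $|r(a_k,v_k)|\ge2^k|v_k|^n$, and all $r(a_k,v_k)$ have the same sign. Let $A$ and $V$ be diagonal, with the entries $a_k$ and $v_k$ repeated $\lfloor2^{-k}|v_k|^{-n}\rfloor$ times. Then $V\in\bS_n$, while the eigenvalues of $\mathcal R_n(f;A,V)$ have constant sign and infinite sum.

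\section{\bf Functions of almost commuting operators}\label{HH}

Let $A$ and $B$ be bounded self-adjoint operators with $[A,B]=AB-BA\in\bS_1$, and let $g\in L^1(\R^2)$ be their Pincus principal function. It is supported in $\sigma(A)\times\sigma(B)$. Aleksandrov and Peller \cite{AP2} proved that for $\varphi,\psi$ in the Besov class $B^1_{\infty,1}(\R^2)$, the commutator of the double operator integrals $\varphi(A,B)$ and $\psi(A,B)$ is of trace class and satisfies the Helton--Howe formula
$$
\trace\big(i[\varphi(A,B),\psi(A,B)]\big)=\frac1{2\pi}\iint(\varphi_x\psi_y-\varphi_y\psi_x)\,g\,dx\,dy.
$$
See \cite{Pe4} and \cite{AP4} for recent developments. Trace class commutators cannot be achieved on all of $C^1$, see \cite{Pe1}. With $\Tr$ in place of the trace, one of the two functions can be any Lipschitz function of one variable.

\begin{thm}
Let $f$ be a Lipschitz function on $\R$, and let $\psi\in B^1_{\infty,1}(\R^2)$. Then $[f(A),\psi(A,B)]\in\cT_0$ and
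$$
\Tr\big(i[f(A),\psi(A,B)]\big)=\frac1{2\pi}\iint f'(x)\psi_y(x,y)g(x,y)\,dx\,dy.
$$
\end{thm}

\Pf We may assume that $\|A\|\le1$. Take the smooth functions $f_m$ from \eqref{conv}. The formula holds for them, and $[A,\psi(A,B)]\in\bS_1$. So it suffices to show that $[f_m(A),Q]$ is a Cauchy sequence in $\cT$ whenever $Q$ is bounded and $[A,Q]\in\bS_1$. We may assume that $Q=Q^*$.

Put $h=f_m-f_l$, $Z=i[Q,h(A)]\in\bS_1$ and $A_t=e^{itQ}Ae^{-itQ}$. Then $A_t-A\in\bS_1$ and
$$
h(A_t)-h(A)=tZ+\sum_{k\ge2}\frac{t^k}{k!}(i\operatorname{ad}Q)^{k-1}Z.
$$
By Lemma \ref{prop}(a) and (c), the last sum has quasi-norm at most $C_Qt^2\|Z\|_\cT$ for $0<t<1$. Hence, for a small fixed $t$, we have $\|Z\|_\cT\le C_Q\|h(A_t)-h(A)\|_\cT$. By \eqref{conv}, this tends to $0$ as $m,l\to\infty$. \bl

\section{\bf Open problems}\label{open}

{\bf Two Lipschitz functions of almost commuting operators.} We have not proved the Helton--Howe formula for arbitrary Lipschitz functions of two variables. Does every pair with trace class commutator admit a linear calculus on all Lipschitz functions that extends the polynomial one, has commutators in $\cT_0$, and satisfies this formula with $\Tr$? Such a calculus need not be the one given by double operator integrals.

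\medskip

{\bf Commuting tuples.} Let two tuples of commuting self-adjoint operators differ by trace class operators. Is the increment of every Lipschitz function in $\cT_0$? The method of \S\,\ref{first} does not apply, because we have no analytic family of commuting tuples that joins them.

\end{document}
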